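\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\hM}{\widehat M}
\newcommand{\E}{\mathcal E}

\title{Gaussian Volume and the Generalized Geroch Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21, 53C23, 49Q22}
\keywords{macroscopic scalar curvature, enlargeable manifold, volume of balls, Brenier map, logarithmic Sobolev inequality}

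\begin{document}

\begin{abstract}
Gromov's generalized Geroch conjecture asserts that the universal cover of a Riemannian $n$-torus contains, for each $r$, a ball of radius $r$ with at least Euclidean volume. It is known for $n=2$. We prove its Gaussian-weighted form, with the sharp constant and rigidity, at every scale and for enlargeable manifolds of every dimension. Consequently, the conjecture holds at all radii after multiplication by a flat torus of large dimension. Without this factor, we prove it up to a relative error $O(n^{-1/3})$ in the radius. We also show that every conformal class on an enlargeable manifold contains a measurable metric whose universal cover satisfies the Euclidean isoperimetric inequality. The proofs glue Brenier maps and use neither spinors nor minimal hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and Statements}
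All manifolds in this paper are smooth, connected and complete, of dimension $n\ge2$. Let $\omega_n$ be the volume of the unit ball of $\R^n$, and let $V(M,r)$ be the supremum of the volumes of the $r$-balls in $M$.

Gromov \cite{Gro86} proposed that $V(M,r)<\omega_nr^n$ should restrict the size of $M$ much as positive scalar curvature does. Kong--Zhu \cite{KZ} confirmed this when $\Ric\ge0$: any uniform deficit in the volume of unit balls lowers the order of volume growth by one. The parallel conjectures for scalar curvature have also been settled, in \cite{KZ,Ge,Ant} for volume growth and in the preprint \cite{OAI} for Urysohn width. What remains is the effect of a small volume deficit when no curvature bound is assumed. The model problem is the following, in the formulation of Guth \cite{Gut10}.

\begin{conjecture}[Generalized Geroch conjecture]\label{conj}
If $\tM$ is the universal cover of a Riemannian $n$-torus, then $V(\tM,r)\ge\omega_nr^n$ for every $r>0$.
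\end{conjecture}

We replace the indicator function of the ball by a Gaussian. Put
\[
 G_t(x,y)=(4\pi t)^{-n/2}e^{-d(x,y)^2/4t},\qquad
 Z(x,t)=\int G_t(x,y)\,d\vol(y).
\]
The \emph{Gaussian volume} $Z$ is the static analogue of Perelman's reduced volume \cite{Per}. It equals $1$ on $\R^n$. In general it is an average of volume ratios:
\begin{equation}\label{eq:average}
 Z(x,t)=\int_0^\infty\theta(x,s)\,d\nu_t(s),\qquad
 \theta(x,s)=\frac{\vol B(x,s)}{\omega_ns^n}.
\end{equation}
Here $\nu_t$ is the probability measure proportional to $s^{n+1}e^{-s^2/4t}ds$, which concentrates at radii $\sqrt{2nt}\,(1+O(n^{-1/2}))$.

A closed oriented manifold is \emph{enlargeable} \cite{GL83} if, for every $\eps>0$, some Riemannian cover has a smooth $\eps$-Lipschitz map to the unit $n$-sphere that is constant outside a compact set and has nonzero degree. We impose no spin condition. Tori and closed oriented manifolds of nonpositive curvature are enlargeable, as is any closed oriented manifold mapping to one of them with nonzero degree.

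\begin{theorem}\label{thm:main}
Let $\tM$ be the universal cover of a closed enlargeable Riemannian manifold $M$. For every $t>0$,
\[
 \max_{x\in\tM}Z(x,t)\ge1 .
\]
Equality holds for some $t$ if and only if $M$ is flat.
\end{theorem}

\begin{corollary}\label{cor:stable}
For every Riemannian torus $M$ there is $k_0$ such that, for all $k\ge k_0$, the product of $M$ with a flat $k$-torus satisfies Conjecture \ref{conj} at every radius.
\end{corollary}

The inequality has a local form. A \emph{box with sides $d_1,\dots,d_n$} in $M$ consists of a relatively compact open set $U$, with closure $K$, and a smooth map $f:M\to\R^n$ such that
\begin{itemize}
\item $|\nabla f_k|\le1$ on $K$ for $k=1,\dots,n$;
\item $f(\partial U)$ is disjoint from $Q=\prod_k(-d_k/2,d_k/2)$;
\item $f|_U$ has nonzero degree over $0$, in $\mathbb Z$ or in $\mathbb Z/2$.
\end{itemize}
We write $\lambda=\pi^2\sum_kd_k^{-2}$ for the first Dirichlet eigenvalue of $Q$. By pulling back a cubical chart of the sphere, one sees that the covers of an enlargeable manifold contain boxes with equal and arbitrarily long sides.

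\begin{theorem}\label{thm:box}
Every box carries a probability measure $m$ such that, for all $t>0$,
\[
 \int_K\log\Big(\int_KG_t(x,y)\,d\vol(y)\Big)dm(x)\ge-\frac43\lambda t .
\]
In particular, if $Z(\cdot,t)\le e^{-\eps}$ on $M$, then every box in $M$ has a side of length at most $2\pi\sqrt{nt/(3\eps)}$.
\end{theorem}

For balls of one prescribed radius, we obtain the conjectured bound asymptotically in the dimension.

\begin{theorem}\label{thm:balls}
For all sufficiently large $n$, the universal cover of every closed enlargeable Riemannian $n$-manifold satisfies
\[
 V(\tM,r)\ge\omega_n\Big(\frac{r}{1+10n^{-1/3}}\Big)^n\qquad\text{for every }r>0 .
\]
\end{theorem}

The method also provides a substitute for uniformization in higher dimensions.

\begin{theorem}\label{thm:iso}
Let $(M^n,g)$ be closed and enlargeable. There is a nonzero function $w\ge0$ in $L^{n/(n-1)}(M)$ whose lift to $\tM$ satisfies
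\[
 n\omega_n^{1/n}\Big(\int_{\tM}(\varphi w)^{\frac n{n-1}}d\vol\Big)^{\frac{n-1}n}
 \le\int_{\tM}|\nabla\varphi|\,w\,d\vol
 \qquad\text{for all }0\le\varphi\in C_c^1(\tM).
\]
\end{theorem}

This is the sharp Euclidean isoperimetric inequality, in functional form, for the possibly degenerate conformal metric $w^{2/(n-1)}g$.

\begin{remark}
Chodosh--Vikman \cite{CV} recently proved Conjecture \ref{conj} for $n=2$, using uniformization. They also average against a measure other than the volume. For arbitrary metrics in dimension $n\ge3$, the sharp results we know of concern the two extreme scales. As $r\to0$, there is the theorem of Schoen--Yau \cite{SY} and Gromov--Lawson \cite{GL83} that tori do not have positive scalar curvature; see \cite{BZ} for enlargeable manifolds in general. As $r\to\infty$, there is the asymptotic volume inequality of Burago--Ivanov \cite{BI}.

Both are limits of Theorem \ref{thm:main}, by \eqref{eq:average} and the expansion $Z=1-\frac t3\Scal+O(t^2)$. Likewise Theorem \ref{thm:box} gives $\min_K\Scal\le4\lambda$ as $t\to0$. This is Gromov's cube inequality \cite{Gro23} up to the factor $(n-1)/n$.

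At a fixed radius, nonsharp bounds are due to Guth \cite{Gut11}, Papasoglu \cite{Pap} and Nabutovsky \cite{Nab}, under more general topological hypotheses. Nabutovsky's threshold $2r^n/n!$ is the volume of a Euclidean ball with radius of order $r/\sqrt n$. Theorem \ref{thm:balls} raises this radius to $(1-o(1))r$.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} as stated, for a single radius in a fixed dimension $n\ge3$. Nor do we prove the Urysohn width bound that Gromov expected from a volume deficit, since bounding all boxes is weaker than bounding the width.
\end{remark}

\subsection{Strategy of proof}
In \cite{KZ,Ge}, points are replaced by heat kernel measures, which are controlled by $\Ric\ge0$. We also replace points by measures, but the control has to come from topology. The main step, Proposition \ref{prop:logsob}, shows that a box carries a weight for which the logarithmic Sobolev inequality holds with the Euclidean constant, up to an error proportional to $\lambda$.

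By Hahn--Banach, it suffices to show that a finite sum of the relevant integrands cannot be negative everywhere. In $\R^n$, sharp Sobolev inequalities are proved by transporting the test function to the extremal one. This idea is due to Gromov \cite{MS}, and Cordero-Erausquin \cite{CE} applied it to the logarithmic inequality. On a box we must first push the test functions to $\R^n$ by some map $F$.

We choose $F$ by a fixed point argument, so that $F(x)$ minimizes a weighted sum of the Brenier potentials which $F$ itself produces. The minimization is reminiscent of the barycenter method \cite{BCG}, and we confine it by the barrier familiar from $\mu$-bubbles \cite{Gro23}. Since $F$ has nonzero degree, its image contains a point where all the potentials are twice differentiable. One determinant inequality at a preimage of that point gives the claim.

To pass from the weight to volumes, we couple the weighted measure to itself with maximal entropy. The logarithmic Sobolev inequality becomes a monotonicity formula for this entropy. Since the two marginals agree, the unknown weight drops out of the final estimate.

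\section{Gluing Brenier maps}
Fix a box $(U,f)$. For a linear map $N:T_xM\to\R^n$, let $\|N\|_1$ be the sum of its singular values. This is a norm, with $\|T\otimes\alpha\|_1=|T||\alpha|$ and $n|\det N|^{1/n}\le\|N\|_1$.

\begin{proposition}\label{prop:transport}
Suppose we are given
\begin{itemize}
\item finitely many nonnegative $\varphi_i\in C^1(M)$ and $q_i\in C(K)$, with $\int_Kq_i\,d\vol\le1$;
\item a positive continuous probability density $\tau$ on a closed ball $D=\{|T|\le L\}\subset\R^n$;
\item a smooth $W:Q\to\R$ with $\nabla^2W\ge cI$ for some $c>0$, and $W\to\infty$ at $\partial Q$.
\end{itemize}
Then there are $x\in U$, $z\in Q$ and $T_i\in D$ such that
\begin{gather}
 \sum_i\varphi_i(x)T_i+\nabla W(z)=0,\label{eq:balance}\\
 n\sum_i\varphi_i(x)\Big(\frac{q_i(x)}{\tau(T_i)}\Big)^{1/n}
 \le\Big\|\nabla^2W(z)\,df_x-\sum_iT_i\otimes d\varphi_i(x)\Big\|_1.\label{eq:transport}
\end{gather}
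\end{proposition}

\begin{proof}
After adding constants to the $q_i$, we may assume that $\mu_i=q_i\vol|_K$ is a probability measure.

\emph{Step 1: potentials.} Let $\nu$ be a probability measure supported in a fixed ball of $\R^n$. By the Brenier--McCann theorem \cite{Bre,McC}, there is a unique Lipschitz convex function $h_\nu$ on $D$ with $h_\nu(0)=0$ whose gradient pushes $\tau$ to $\nu$. The Lipschitz constants are uniformly bounded, and gradients of convergent convex functions converge almost everywhere. By Arzel\`a--Ascoli and uniqueness, $\nu\mapsto h_\nu$ is therefore continuous from the weak to the uniform topology. So is
\[
 \nu\mapsto\Psi_\nu,\qquad \Psi_\nu(y)=\max_{T\in D}\big(\langle T,y\rangle-h_\nu(T)\big).
\]
The function $\Psi_\nu$ is convex on $\R^n$, with subgradients in $D$. If $\nabla h_\nu(T)=y$, then $T\in\partial\Psi_\nu(y)$. Hence
\begin{equation}\label{eq:MA}
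 \nu(E)\le\int_{\partial\Psi_\nu(E)}\tau\qquad\text{for every compact }E\subset\R^n.
\end{equation}

\emph{Step 2: the fixed point.} Let $\mathcal C$ be the closed convex set of continuous $F:K\to\R^n$ with $F-f$ taking values in $\overline Q$. For $F\in\mathcal C$, put $\Psi_i=\Psi_{F_*\mu_i}$, and let $\widehat F(x)$ be the unique minimizer of
\[
 y\longmapsto\sum_i\varphi_i(x)\Psi_i(y)+W(y-f(x)),\qquad y\in f(x)+Q .
\]
For $y=\widehat F(x)$ and $z=y-f(x)$, equation \eqref{eq:balance} holds with some $T_i\in\partial\Psi_i(y)$. This bounds $|\nabla W(z)|$. Since $W(z)\le W(0)+\langle\nabla W(z),z\rangle$, the point $z$ lies in a compact convex subset of $Q$ that is independent of $F$ and $x$.

Take a second point $x'$, with corresponding $y'$ and $z'$, and put
\[
 \delta=|f(x)-f(x')|+\sum_i|\varphi_i(x)-\varphi_i(x')|.
\]
Subtract the two equations \eqref{eq:balance} and pair with $y-y'$. Monotonicity of $\partial\Psi_i$ gives
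\[
 c|z-z'|^2-C\delta|z-z'|\le\langle\nabla W(z)-\nabla W(z'),y-y'\rangle
 \le L\delta\,(|z-z'|+\delta).
\]
Thus $|\widehat F(x)-\widehat F(x')|\le C'\delta$, with $C'$ independent of $F$. The map $F\mapsto\widehat F$ sends $\mathcal C$ into a compact subset of $\mathcal C$, and it is continuous by Step 1 and the uniform convexity of $W$. Schauder's theorem gives $F\in\mathcal C$ with $\widehat F=F$. This $F$ is Lipschitz.

\emph{Step 3: a good point.} Since $Q$ is convex and symmetric, the linear homotopy from $f$ to $F$ has no zero on $\partial U$. So $F$ has nonzero degree over $0$, and $F(U)$ contains a neighborhood of $0$. By Alexandrov's theorem \cite[Theorem 14.25]{Vil}, we can choose $x\in U$ so that, at $y=F(x)$ and for every $i$,
\begin{equation}\label{eq:alex}
 \partial\Psi_i(y+v)=T_i+A_iv+o(|v|),
\end{equation}
with $A_i$ symmetric and positive semidefinite. Put $z=y-f(x)$ and
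\[
 B=\sum_i\varphi_i(x)A_i+\nabla^2W(z),\qquad
 N=\nabla^2W(z)\,df_x-\sum_iT_i\otimes d\varphi_i(x).
\]
Expand \eqref{eq:balance} at $\exp_x\xi$, using \eqref{eq:alex} and the Lipschitz bound for $F$. This gives
\[
 B\big(F(\exp_x\xi)-y\big)=N\xi+o(|\xi|).
\]
As $B$ is positive definite, $F$ is differentiable at $x$ and $B\,dF_x=N$.

\emph{Step 4: determinants.} Apply \eqref{eq:MA} to $\nu=F_*\mu_i$ and $E=F(\overline B(x,\rho))$, and let $\rho\to0$. The left side is at least $(q_i(x)+o(1))\omega_n\rho^n$. By \eqref{eq:alex}, the set $\partial\Psi_i(E)$ lies within distance $o(\rho)$ of $T_i+A_i\,dF_x(\{|\xi|\le\rho\})$. Therefore
\[
 q_i(x)\le\tau(T_i)\det A_i\,|\det dF_x| .
\]
Minkowski's determinant inequality gives $\sum_i\varphi_i(x)(\det A_i)^{1/n}\le(\det B)^{1/n}$. Hence the left side of \eqref{eq:transport} is at most $n|\det(B\,dF_x)|^{1/n}\le\|N\|_1$.
\end{proof}

\section{Weights with Euclidean Sobolev constants}
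\begin{lemma}\label{lem:HB}
Let $X$ be a compact metric space, and let $\mathcal A\subset C(X)$ be invariant under multiplication by positive constants. Suppose that every finite sum of elements of $\mathcal A$ has nonnegative maximum. Then there is a probability measure $m$ on $X$ with $\int H\,dm\ge0$ for all $H\in\mathcal A$.
\end{lemma}

\begin{proof}
The finite sums form a convex cone disjoint from the open cone of negative functions. A functional separating the two cones is a nonzero positive measure.
\end{proof}

Write $c_t=n+\frac n2\log(4\pi t)$.

\begin{proposition}\label{prop:logsob}
Every box carries a probability measure $m=w\vol|_K$, with $w\log w$ integrable, such that
\begin{equation}\label{eq:logsob}
 \int u^2(\log q+c_t)\,dm\le4t\int\big(|\nabla u|^2+\lambda u^2\big)\,dm
\end{equation}
for all $t>0$, all locally Lipschitz $u$, and all measurable $q\ge0$ with $\int_Kq\,d\vol\le1$.
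\end{proposition}

\begin{proof}
Consider finitely many triples $(u_i,q_i,t_i)$ as in the statement, with $u_i\in C^1(M)$ and $q_i$ positive and continuous. We claim that
\begin{equation}\label{eq:somewhere}
 \max_K\sum_i\Big(4|\nabla u_i|^2+4\lambda u_i^2-\frac{u_i^2}{t_i}(\log q_i+c_{t_i})\Big)\ge0 .
\end{equation}
This is clear if $\rho=(\sum u_i^2)^{1/2}$ vanishes somewhere on $K$. Otherwise $\sum|\nabla(u_i/\rho)|^2\le\rho^{-2}\sum|\nabla u_i|^2$, so we may assume that $\sum u_i^2=1$ near $K$.

Put $s_i=\sqrt{2t_i}$. Let $\gamma_L$ be the standard Gaussian measure of $D$, and apply Proposition \ref{prop:transport} with
\[
 \varphi_i=\frac{u_i^2}{s_i},\qquad
 \tau(T)=\frac{e^{-|T|^2/2}}{(2\pi)^{n/2}\gamma_L},\qquad
 W(z)=-2\sum_k\log\cos\frac{\pi z_k}{d_k}.
\]
At the resulting point, put $h=\sum_iu_i^2T_i/s_i=-\nabla W(z)$. The Hessian of $W$ is diagonal, with entries $2\pi^2/d_k^2+h_k^2/2$. Thus
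\[
 \|\nabla^2W\,df\|_1\le2\lambda+\tfrac12|h|^2.
\]
Since $\sum u_i\,du_i=0$, we also have
\begin{align*}
 \Big\|\sum_iT_i\otimes d\varphi_i\Big\|_1
 &=\Big\|2\sum_iu_i\Big(\frac{T_i}{s_i}-h\Big)\otimes du_i\Big\|_1
 \le\frac12\sum_iu_i^2\Big|\frac{T_i}{s_i}-h\Big|^2+2\sum_i|\nabla u_i|^2\\
 &=\sum_i\frac{u_i^2|T_i|^2}{2s_i^2}-\frac12|h|^2+2\sum_i|\nabla u_i|^2 .
\end{align*}
The inequality $na^{1/n}\ge n+\log a$, applied to $a=s_i^nq_i/\tau(T_i)$, gives
\[
 n\varphi_i\Big(\frac{q_i}{\tau(T_i)}\Big)^{1/n}
 \ge\frac{u_i^2}{s_i^2}\Big(\log q_i+c_{t_i}+\frac{|T_i|^2}2+\log\gamma_L\Big).
\]
Insert these three estimates in \eqref{eq:transport}. The terms containing $h$ and $T_i$ cancel, and we are left with
\[
 \sum_i\frac{u_i^2}{2t_i}\big(\log q_i+c_{t_i}+\log\gamma_L\big)\le2\lambda+2\sum_i|\nabla u_i|^2
\]
at some point of $K$. Letting $L\to\infty$ proves \eqref{eq:somewhere}.

Lemma \ref{lem:HB} now gives a probability measure $m$ satisfying \eqref{eq:logsob} for $u\in C^1$ and positive continuous $q$. Recall the variational formula for entropy. For a probability measure $\mu$ on $K$, the supremum of $\int\log q\,d\mu$ over these $q$ is $\int\log(d\mu/d\vol)\,d\mu$ if $\mu\ll\vol$, and is $+\infty$ otherwise. Taking $u=1$ shows that $m=w\vol$ with $w\log w$ integrable. We can then pass to locally Lipschitz $u$ by mollification. By Jensen's inequality, allowing measurable $q$ does not increase the supremum for $\mu$ proportional to $u^2m$. This proves \eqref{eq:logsob} in general.
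\end{proof}

To compare covers of a closed manifold $M$, let $\Gamma=\pi_1(M)$ and $\hM=\Gamma'\backslash\tM$. For a function $H$ on $\tM$ that is nonnegative or compactly supported, and a coset $c=\Gamma'\gamma$, define
\begin{equation}\label{eq:fold}
 H^c(\hat x)=\sum_{x\text{ over }\hat x}H(\gamma^{-1}x),\qquad
 \overline H=\sum_{\gamma\in\Gamma}H\circ\gamma .
\end{equation}
Then $\int_{\hM}H^c=\int_{\tM}H$, and $\sum_cH^c=\overline H$ descends to $M$. If $H$ has compact support, only finitely many $H^c$ are nonzero on a given compact set.

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Put $\kappa=n\omega_n^{1/n}$. Take finitely many nonnegative $\varphi_i\in C_c^1(\tM)$ and $\psi_i\in C_c(\tM)$ with $\int\psi_i^n\le1$, and let
\[
 H=\sum_i\big(|\nabla\varphi_i|-\kappa\varphi_i\psi_i\big).
\]
Choose a cover $\hM$ containing a box with all sides equal to $d$. Apply Proposition \ref{prop:transport} to the pairs $(\varphi_i^c,(\psi_i^n)^c)$, with $\tau$ uniform on the unit ball and $W=-\frac d\pi\sum_k\log\cos(\pi z_k/d)$. By \eqref{eq:balance},
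\[
 \|\nabla^2W\,df\|_1\le\frac\pi d\big(n+|\nabla W|^2\big)
 \le\frac\pi d\Big(n+\max_M\big(\textstyle\sum_i\overline{\varphi_i}\big)^2\Big)=\frac Cd .
\]
We have $|\nabla\varphi_i^c|\le|\nabla\varphi_i|^c$ and $\varphi_i^c\,((\psi_i^n)^c)^{1/n}\ge(\varphi_i\psi_i)^c$. Hence \eqref{eq:transport} gives $\max\overline H\ge-C/d$. Since $d$ is arbitrarily large, $\max\overline H\ge0$.

Lemma \ref{lem:HB} yields a probability measure on $M$ whose lift $\widetilde m$ satisfies $\kappa\int\varphi\psi\,d\widetilde m\le\int|\nabla\varphi|\,d\widetilde m$ for all $\varphi,\psi$ as above. By duality in $\psi$, the measure $\varphi\widetilde m$ has a density whose $L^{n/(n-1)}$ norm is at most $\kappa^{-1}\int|\nabla\varphi|\,d\widetilde m$. This is the assertion.
\end{proof}

\section{Entropic couplings and proof of the Gaussian theorems}
Theorem \ref{thm:box} is the case $h=0$ of the next proposition. The general case will give rigidity.

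\begin{proposition}\label{prop:entropy}
Let $m$ be the measure of Proposition \ref{prop:logsob}. For all $t>0$ and $h\in C(K)$,
\begin{equation}\label{eq:tilted}
 \int_K\log\Big(\int_KG_t(x,y)e^{h(y)-h(x)}\,d\vol(y)\Big)dm(x)\ge-\frac43\lambda t.
\end{equation}
\end{proposition}

\begin{proof}
A \emph{coupling} is a bounded measurable $p\ge0$ on $K\times K$ such that both marginals of $p\,m\otimes m$ equal $m$. Define
\[
 S(t)=\sup_p\iint p(x,y)\log\frac{G_t(x,y)}{p(x,y)\,w(y)}\,dm(x)\,dm(y).
\]
Inserting the factor $e^{h(y)-h(x)}$ in the numerator does not change the integral. Jensen's inequality for the probability measures $p(x,\cdot)\,m$ then shows that the left side of \eqref{eq:tilted} is at least $S(t)$. It remains to prove $S(t)\ge-\frac43\lambda t$.

\emph{The maximizer.} This is the classical Schr\"odinger problem \cite{Leo}. Put $\mathcal Ga=\int G_t(x,\cdot)a(x)\,dm(x)$. On the set of nonnegative $a\in C(K)$ with $\int a\,dm=1$, consider the map sending $a$ to $1/\mathcal Ga$, normalized to have integral one. It is continuous and has precompact image, so it has a fixed point. After multiplying by a constant, we obtain $a>0$ with $a=1/\mathcal Ga$. This formula extends $a$ to a locally Lipschitz function on $M$. Then
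\[
 p_t(x,y)=a(x)a(y)G_t(x,y)
\]
is a coupling. It is a maximizer, because the functional takes the value $-2\int\log a\,dm-\iint p\log(p/p_t)$ at any coupling $p$. Set
\[
 e(t)=\iint\frac{d(x,y)^2}{4t}\,p_t\,dm\,dm .
\]
The function $S(t)+\frac n2\log t$ is a supremum of affine functions of $1/t$. Thus $S$ is locally Lipschitz, and for almost every $t$,
\begin{equation}\label{eq:Sprime}
 tS'(t)=e(t)-\frac n2 .
\end{equation}

\emph{The differential inequality.} We have $\int p_t(x,y)\,dm(x)=1$ for every $y\in M$. Hence, for almost every $y$, the vector
\[
 \nabla_y\log p_t=\nabla\log a(y)-\frac{\nabla_yd(x,y)^2}{4t}
\]
has mean zero with respect to $p_t(x,y)\,dm(x)$. Its second moment is therefore the variance of $\nabla_yd^2/4t$, which is at most the mean of $d^2/4t^2$. Since $m\ll\vol$, it follows that
\[
 4t\iint|\nabla_y\sqrt{p_t}|^2\,dm\,dm\le e(t).
\]
Apply \eqref{eq:logsob} to $u^2=p_t(x,\cdot)$ and $q=p_t(x,\cdot)w$, and integrate in $x$. We get
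\[
 \iint p_t\log\big(p_t\,w(y)\big)\,dm\,dm+c_t\le e(t)+4\lambda t,
\]
which says that $S(t)\ge n-2e(t)-4\lambda t$. With \eqref{eq:Sprime}, this becomes $S+2tS'\ge-4\lambda t$. In other words,
\begin{equation}\label{eq:monotone}
 \sqrt t\,\Big(S(t)+\frac43\lambda t\Big)\quad\text{is nondecreasing.}
\end{equation}

\emph{Small times.} For $t\le1$, partition $K$ into at most $Ct^{-n/2}$ Borel sets $E$ of diameter at most $\sqrt t$. The coupling $p=\sum_{m(E)>0}\mathbf 1_{E\times E}/m(E)$ satisfies $\iint p\log p\le\log(Ct^{-n/2})$. Hence $S$ is bounded below on $(0,1]$. The quantity in \eqref{eq:monotone} therefore has a nonnegative limit at $0$, and so it is nonnegative for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $t_0>0$. For $v\in C(M)$, viewed as a function on $\tM$, put
\[
 \mathcal Kv(x)=\int_{\tM}G_{t_0}(x,y)v(y)\,d\vol(y).
\]
Volume growth on $\tM$ is at most exponential, so $\mathcal K$ has a continuous, positive and symmetric kernel on $M\times M$. Note that $\mathcal K1=Z(\cdot,t_0)$.

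Choose boxes in covers $\hM_j$ with $\lambda_j\to0$. Let $m_j$ be their measures and $\overline m_j$ the images of these on $M$. After passing to a subsequence, $\overline m_j$ converges weakly to a probability measure $\overline m$. The function $G_{t_0}$ of $\hM_j$ is at most the sum of that of $\tM$ over the lifts of the second variable. Thus \eqref{eq:tilted} gives, in the limit,
\begin{equation}\label{eq:limit}
 \int_M\log\big(e^{-h}\mathcal Ke^h\big)\,d\overline m\ge0\qquad\text{for all }h\in C(M).
\end{equation}
Taking $h=0$ proves the inequality. Flat metrics clearly give equality.

Conversely, suppose that $\mathcal K1\le1$. Then $\mathcal K1=1$ holds $\overline m$-almost everywhere, and $h=0$ minimizes the left side of \eqref{eq:limit}. The first variation gives $\int(\mathcal Kh-h)\,d\overline m=0$ for all $h$. So $\overline m$ has a continuous density $v$ with $v=\mathcal Kv$. Evaluating at a maximum point of $v$ shows that $v$ is constant.

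Next we transfer \eqref{eq:logsob} to $\tM$. Let $t>0$ and $u\in C_c^1(\tM)$, and let $q>0$ be continuous with $\int_{\tM}q\le1$. Put
\[
 H=4t|\nabla u|^2-u^2(\log q+c_t).
\]
In the notation \eqref{eq:fold} for $\hM_j$, the Lipschitz function $u_c=\sqrt{(u^2)^c}$ satisfies
\[
 |\nabla u_c|^2\le(|\nabla u|^2)^c,\qquad u_c^2\log q^c\ge(u^2\log q)^c.
\]
Apply \eqref{eq:logsob} to $(u_c,q^c)$ and sum over $c$. This gives $\int\overline H\,d\overline m_j\ge-4t\lambda_j\max\overline{u^2}$. Since $\overline m$ is a multiple of the volume, we conclude that
\begin{equation}\label{eq:unweighted}
 \int_{\tM}\big(4t|\nabla u|^2-u^2(\log q+c_t)\big)\,d\vol\ge0 .
\end{equation}

Fix $x\in\tM$, and put $q=G_t(x,\cdot)/Z(x,t)$ and $\ell(t)=\log Z(x,t)$. By cutting off and mollifying, \eqref{eq:unweighted} extends to $u=\sqrt q$ and to its smooth compactly supported perturbations. At $u=\sqrt q$, its left side equals $\ell+2t\ell'$. Thus $\sqrt t\,\ell(t)$ is nondecreasing. It tends to $0$ as $t\to0$ and is nonpositive at $t_0$, so it vanishes on $(0,t_0]$.

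For $t<t_0$, the function $\sqrt q$ therefore minimizes the quadratic form in \eqref{eq:unweighted}. Near $x$, the Euler--Lagrange equation $-4t\Delta u=(\log q+c_t)u$ reduces to $\Delta d(x,\cdot)^2=2n$. So the volume density in normal coordinates at $x$ is identically $1$ near the origin. As $x$ is arbitrary, $\Ric=0$ and all small balls have Euclidean volume. The equality case of Bishop's inequality shows that $M$ is flat.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
We may assume that $M$ is not flat. Let $k\ge4$ and write $r^2=2kt$. The ball of radius $r$ about $(x,0)$ in $\tM\times\R^k$ has volume $\omega_k\int(r^2-d(x,\cdot)^2)_+^{k/2}$. Its ratio to the Euclidean volume is
\[
 Z_k(x,t)=\int_0^\infty\theta(x,\sqrt t\,\sigma)\,\rho_k(\sigma)\,d\sigma ,
\]
where $\rho_k$ is the probability density proportional to $\sigma^{n+1}(1-\sigma^2/2k)_+^{k/2-1}$. The $\rho_k$ are bounded by $C\sigma^{n+1}e^{-\sigma^2/8}$ and converge to the density of $\nu_1$.

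A nonflat torus has a point $x$ with $\Scal(x)<0$ \cite{GL83}. At this point, $\theta(x,s)\ge1+cs^2-Cs^4$ for all $s$, with $c>0$. So $Z_k(x,t)>1$ for $t\le t_1$, where $t_1>0$ is independent of $k$. By \cite{BI}, a nonflat torus satisfies $\lim_{s\to\infty}\theta(x,s)>1$. So $Z_k(x,t)>1$ for $t\ge t_2$, where $t_2$ is also independent of $k$. On $M\times[t_1,t_2]$, we have $Z_k\to Z$ uniformly by \eqref{eq:average}, and $\max_xZ(x,t)>1$ by Theorem \ref{thm:main}. This covers the remaining radii when $k$ is large.
\end{proof}

\section{Balls of a single radius}
A bound on $V(M,1)$ says nothing about the tails of $Z$, so Theorem \ref{thm:balls} needs a separate argument. Fix a box and its measure $m$, and put $\E(u)=\int(|\nabla u|^2+\lambda u^2)\,dm$. If $\vol\{u\ne0\}\le v$, take $q=\mathbf 1_{\{u\ne0\}}/v$ in \eqref{eq:logsob} and optimize in $t$. Since $\omega_n\le(2\pi e/n)^{n/2}$, we obtain the Faber--Krahn inequality
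\begin{equation}\label{eq:FK}
 \E(u)\ge\frac{\pi en}2\,v^{-2/n}\int u^2\,dm
 \ge\frac{n^2}4\Big(\frac{\omega_n}v\Big)^{2/n}\int u^2\,dm .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
By scaling, take $r=1$. We work in a cover $\hM$ containing a box with $\lambda\le1$, and note that $V(\hM,1)\le V(\tM,1)$. Put
\[
 \eta=n^{-1/3},\qquad r_j=(1-\eta)^j,\qquad
 v_j=(1+10\eta)^{-n}\omega_nr_j^{\,n+1},\qquad \Lambda_j=2\eta^{-5}r_j^{-2}.
\]
Suppose that $V(\hM,1)\le v_0$. We construct bounded Lipschitz functions $\zeta_j$ such that, with $E_j=\{\zeta_j\ne0\}$,
\begin{equation}\label{eq:induction}
 \int\zeta_j^2\,dm=1,\qquad \E(\zeta_j)\le\Lambda_j,\qquad
 \vol\big(B(x,r_j)\cap E_j\big)\le v_j\quad(x\in E_j).
\end{equation}
Start with $\zeta_0=1$. Given $\zeta_j$, define
\[
 A=\{y\in E_j:\vol(B(y,r_{j+1})\cap E_j)>v_{j+1}\},\qquad
 \vartheta=\frac\pi2\min\Big\{1,\frac{d(\cdot,A)}{\eta^2r_j}\Big\}.
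\]
Put $\chi=\zeta_j\cos\vartheta$ and $\zeta=\zeta_j\sin\vartheta$. Then
\begin{equation}\label{eq:split}
 \E(\chi)+\E(\zeta)=\E(\zeta_j)+\int\zeta_j^2|\nabla\vartheta|^2\,dm
 \le\Lambda_j+\frac{\pi^2}{4\eta^4r_j^2}\le\Lambda_{j+1}.
\end{equation}

To bound $\E(\chi)$ from below, we decompose $\chi$ into functions supported in balls. Set
\[
 \rho=(1-\eta+\eta^2)r_j,\qquad b=\frac{n(1+3\eta)}{2r_j},\qquad \eps=e^{-b(r_j-\rho)},
\]
and let $k(s)=(\min\{1,e^{-b(s-\rho)}\}-\eps)_+$. This function vanishes for $s\ge r_j$ and satisfies $|k'|\le b(k+\eps)$. Let $N(y)$ and $N_1(y)$ be the norms in $L^2(E_j,\vol)$ of $k(d(\cdot,y))$ and $k'(d(\cdot,y))$.

If $\chi(y)\ne0$, then $y\in E_j$ and $d(y,A)<\eta^2r_j$. Hence
\[
 N(y)\ge(1-\eps)\sqrt{v_{j+1}},\qquad N_1(y)\le b\big(N(y)+\eps\sqrt{v_j}\big).
\]
Since $n\eta^3=1$, we have
\[
 \eps^2\frac{v_j}{v_{j+1}}
 =e^{-n(1+3\eta)(\eta-\eta^2)}(1-\eta)^{-n-1}
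 =\exp\Big(-\frac3{2\eta}+O(1)\Big).
\]
For large $n$, it follows that $N_1/N\le n(1+4\eta)/(2r_j)$ on $\{\chi\ne0\}$.

For $x\in E_j$, let $u_x(y)=\chi(y)k(d(x,y))/N(y)$, extended by zero where $\chi=0$. This function vanishes outside $B(x,r_j)\cap E_j$. Differentiating the unit vector $k(d(\cdot,y))/N(y)$ of $L^2(E_j)$ gives, almost everywhere,
\[
 \int_{E_j}u_x^2\,d\vol(x)=\chi^2,\qquad
 \int_{E_j}|\nabla u_x|^2\,d\vol(x)\le|\nabla\chi|^2+\chi^2\frac{N_1^2}{N^2}.
\]
Apply \eqref{eq:FK} to each $u_x$ and integrate in $x$. We find
\[
 \E(\chi)\ge\frac{n^2}{4r_j^2}\big((1+10\eta)^2-(1+4\eta)^2\big)\int\chi^2\,dm
 \ge\frac{3}{\eta^5r_j^2}\int\chi^2\,dm .
\]
The last coefficient exceeds $\Lambda_{j+1}$ when $n$ is large. As $\int(\chi^2+\zeta^2)\,dm=1$, inequality \eqref{eq:split} forces $\int\zeta^2\,dm>0$ and $\E(\zeta)\le\Lambda_{j+1}\int\zeta^2\,dm$. Since $\{\zeta\ne0\}\subset E_j\setminus A$, a multiple of $\zeta$ satisfies \eqref{eq:induction} for $j+1$.

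Finally, cover $K$ by finitely many charts. Using a lattice in each chart, we obtain Lipschitz functions $\beta_\alpha$ with supports of diameter less than $r_j$, such that $\sum\beta_\alpha^2=1$ and $\sum|\nabla\beta_\alpha|^2\le Cr_j^{-2}$ near $K$. The constant $C$ is independent of $j$. By \eqref{eq:induction}, each $\beta_\alpha\zeta_j$ is nonzero on a set of volume at most $v_j$. Summing \eqref{eq:FK} over $\alpha$ gives
\[
 \frac{n^2}4\,r_j^{-2-2/n}\le(2\eta^{-5}+C)\,r_j^{-2}.
\]
This is false for large $j$. Hence $V(\hM,1)>v_0$, as required.
\end{proof}

\begin{thebibliography}{BCG95}
\bibitem[Ant26]{Ant} G. Antonelli, \emph{Universal volume growth bounds from positive intermediate curvature}, arXiv:2608.14507.
\bibitem[BCG95]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
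\bibitem[BI95]{BI} D. Burago and S. Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. 5 (1995).
\bibitem[Bre91]{Bre} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).
\bibitem[BZ26]{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem[CE02]{CE} D. Cordero-Erausquin, \emph{Some applications of mass transport to Gaussian-type inequalities}, Arch. Ration. Mech. Anal. 161 (2002).
\bibitem[CV26]{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.
\bibitem[Ge26]{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
\bibitem[GL83]{GL83} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
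\bibitem[Gro86]{Gro86} M. Gromov, \emph{Large Riemannian manifolds}, Lecture Notes in Math. 1201, Springer, 1986, 108--121.
\bibitem[Gro23]{Gro23} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, World Scientific, 2023.
\bibitem[Gut10]{Gut10} L. Guth, \emph{Metaphors in systolic geometry}, Proceedings of the ICM, Hyderabad, 2010.
\bibitem[Gut11]{Gut11} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. 173 (2011).
\bibitem[KZ26]{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.
\bibitem[L\'eo14]{Leo} C. L\'eonard, \emph{A survey of the Schr\"odinger problem and some of its connections with optimal transport}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem[McC95]{McC} R. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995).
\bibitem[MS86]{MS} V. Milman and G. Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, with an appendix by M. Gromov, Lecture Notes in Math. 1200, Springer, 1986.
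\bibitem[Nab22]{Nab} A. Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022).
\bibitem[OAI26]{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, github.com/openai/math.
\bibitem[Pap20]{Pap} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020).
\bibitem[Per02]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem[SY79]{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem[Vil09]{Vil} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.
\end{thebibliography}

\end{document}
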